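\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\renewcommand{\labelenumi}{(\roman{enumi})}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\numberwithin{equation}{section}
\newtheorem{dfn}{Definition}[section]
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{prp}[dfn]{Proposition}
\newtheorem{lmm}[dfn]{Lemma}

\begin{document}

\title{On the zero-entropy locus of the H\'enon family}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the set of parameters for which the real H\'enon map $f_{a,b}(x,y)=(x^2-a-by,x)$ has zero topological entropy. Its boundary, the \textit{boundary of chaos}, is an analytic curve when $|b|$ is small. Arai and Ishii conjectured that the whole boundary is piecewise real analytic.

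We disprove this conjecture by locating the boundary near the parameter $(a,b)=(-1,1)$. It forms an infinitely flat cusp, $|1-b|=\exp(-(2\pi^2+o(1))/h)$, where $h^4=(1+b)^2+4a$. We also show that the route to chaos changes infinitely often along the cusp: infinitely many parameters on the boundary carry two coexisting odometers with different rotation numbers.

No computer assistance is used. The location of the cusp comes from Fourier analysis along orbits and a variational argument. The odometers are obtained by combining plane topology and complex analysis with the structure theorem of Crovisier, Pujals and Tresser.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction and Statements of Results}\label{section1}

\subsection{Preliminaries}

Consider the H\'enon family~\cite{H}
\[f_{a,b}:(x,y)\longmapsto(x^2-a-by,\ x),\qquad (a,b)\in\R\times\R^{\times}.\]
The map $f=f_{a,b}$ has constant Jacobian $b$, and its inverse is affinely conjugate to $f_{a/b^2,1/b}$. The points of $\C^2$ with bounded orbit form a compact set, and each iterate of $f$ has finitely many fixed points in $\C^2$~\cite{FM}. We write $K$ for the set of \textit{real} points with bounded orbit and $\htop(f)$ for the topological entropy of $f|_K$.

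As $a$ increases, the entropy passes from $0$ to $\log 2$. The upper end of this transition is well understood. Extending work of Bedford and Smillie~\cite{BS}, Arai and Ishii~\cite{AI} proved that the locus of entropy $\log 2$ is bounded by two real analytic arcs, which were later shown to be monotone~\cite{AIT}. This article concerns the lower end, the \textit{zero-entropy locus}
\[\cZ\equiv\bigl\{(a,b)\in\R\times\R^{\times}:\htop(f_{a,b})=0\bigr\}.\]
By Katok's theorem~\cite{K}, a map of positive entropy has a hyperbolic horseshoe for some iterate. Hence $\cZ$ is closed, and it contains every parameter with finitely many periodic points.

For small $|b|$, the boundary $\partial\cZ$ is a single analytic curve, at which one cascade of period doublings accumulates~\cite{GST, CLM}. In Subsection~1.3 of~\cite{AI} it is conjectured that $\partial\cZ$ is piecewise real analytic. Related questions and conjectures appear in~\cite{X} and~\cite{CLPY}.

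The end product of a cascade is an odometer. In this article an \textit{odometer} of $f$ is a compact invariant set $\cC$ with two properties:
\begin{itemize}
\item it has a basis of open neighborhoods $U$ with $f(\overline U)\subset U$;
\item $f|_{\cC}$ is semi-conjugate to an adding machine on a Cantor set, by a map that is one-to-one over almost every point.
\end{itemize}
These are the generalized odometers of~\cite{CPT}. An odometer contains no periodic point and carries a unique invariant probability measure. For the parameters considered below it therefore has a \textit{rotation number} around the attracting fixed point of $f$ (see Subsection~\ref{subsection5.2}).

\subsection{Main results}

Put $\Delta\equiv(1+b)^2+4a$. Along a periodic orbit the sum of $x^2-(1+b)x-a$ vanishes. When $\Delta\leq0$ this leaves at most one periodic point, so $(a,b)\in\cZ$. When $\Delta>0$ we set
\[h=h(a,b)\equiv\Delta^{1/4}.\]
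Note that $\Delta=0$ at $(a,b)=(-1,1)$.

\medskip

\noindent
\textbf{Main Theorem.}
{\itshape For every $\varepsilon>0$ there is a neighborhood $\mathcal U$ of $(-1,1)$ such that the following hold in $\mathcal U\cap\{\Delta>0\}$.
\begin{enumerate}
\item If $|1-b|\geq\exp(-(2\pi^2-\varepsilon)/h)$, then every real periodic point of $f_{a,b}$ is fixed. In particular $\htop(f_{a,b})=0$.
\item If $|1-b|\leq\exp(-(2\pi^2+\varepsilon)/h)$, then $\htop(f_{a,b})>0$.
\item There is a sequence of parameters in $\partial\cZ\cap\{b<1\}$ tending to $(-1,1)$, at each of which $f_{a,b}$ has two odometers with different rotation numbers.
\end{enumerate}}

\medskip

Call a subset of the plane \textit{piecewise real analytic} if it is locally a finite union of real analytic images of compact intervals. Corners and singular parametrizations are allowed.

\medskip

\noindent
\textbf{Main Corollary.}
{\itshape The point $(-1,1)$ is a non-isolated point of $\partial\cZ$, and
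\[h\log|1-b|\longrightarrow-2\pi^2\qquad\mbox{as }(a,b)\to(-1,1)\mbox{ in }\partial\cZ.\]
No non-constant real analytic path $[0,1]\to\partial\cZ$ starts at this point. Thus $\partial\cZ$ is not piecewise real analytic, and $\cZ$ is not subanalytic.}

\medskip

One might hope to keep a finite description of $\partial\cZ$ by allowing arcs that are singular at an endpoint, each of which follows its own cascade. The proof of (iii) rules this out as well. Every boundary parameter near the cusp with $b<1$ has an odometer. The rotation numbers of these odometers are positive rationals, so they are constant along any continuous family, and yet they tend to zero at the cusp.

Let us compare these results with earlier work. Exponentially small effects in analytic maps close to the identity are classical~\cite{N, FS}. The exponent $2\pi^2/h$ is known for the splitting of separatrices of area-preserving maps near a saddle-center bifurcation~\cite{G, GS}, and thin homoclinic zones of quadratic maps were studied numerically in~\cite{GN}. Claim (ii) is what those works lead one to expect. We give a short independent proof, and the positivity it exploits is akin to that of the Borel transform in~\cite{GS}.

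The position of the separatrices does not by itself locate $\partial\cZ$, because horseshoes can appear in resonances before the saddle has a homoclinic point. The content of (i) is that, at the same exponential order, all periodic orbits of all periods disappear. As for (iii), coexisting period doubling attractors have been constructed near homoclinic tangencies~\cite{P}. In our examples the entropy of the whole map is zero.

\subsection{Open questions}

Our description of $\partial\cZ$ is local, and it leaves a weaker form of the conjecture open: is $\partial\cZ$ a locally finite union of analytic arcs in the open strip $\{|b|<1\}$? We expect the parameters in (iii) to be corners of $\partial\cZ$, but we do not prove that the boundary fails to be smooth there. Both questions seem to require convergence of renormalization for Jacobians that are not small.

It would also be interesting to find the analogue of the Main Theorem near $(a,b)=(0,-1)$, and to know which rotation numbers occur on $\partial\cZ$.

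\subsection{Outline of proof}

Near $(-1,1)$, bounded orbits are close to samples, with step $h$, of solutions of $V''=V-V^2$. These solutions are holomorphic in the strip $|\Im t|<\pi$. In Section~\ref{section2} we deduce that the spectrum of every periodic orbit decays almost like $e^{-\pi|\xi|/h}$, uniformly in the period. An exact energy balance shows that the dissipation $1-b$ can be compensated only by triples of frequencies with sum $\pm2\pi$. This gives (i).

In Section~\ref{section3} we take a symmetric homoclinic orbit for $b=1$ and replace its Fourier transform by its absolute value. This lowers a variational quotient by an amount that we can bound from below. The gain forces the separatrices to split, which gives (ii).

For (iii) we need the structure theorem of~\cite{CPT}. Its hypothesis, mild dissipation, was verified in~\cite{CP} for $|b|<1/4$, whereas our $b$ is close to $1$. Section~\ref{section4} therefore supplies a proof for $0<b<1$. In Section~\ref{section5} we follow rotation numbers along continua in $\partial\cZ$ and finish the proof.

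Throughout, $c$ and $C$ denote positive constants that do not depend on $h$, on $b$ or on the orbit under consideration.

\section{Zero Entropy Outside the Cusp}\label{section2}

In this section and the next we assume that $h>0$ and $\gamma\equiv1-b\geq0$ are small. The fixed points of $f$ are $(x^{\pm},x^{\pm})$ with $x^{\pm}=(1+b\pm h^2)/2$. Write an orbit as $(x_n,x_{n-1})$ and put $v_n\equiv x^+-x_n$. Orbits then correspond to solutions of
\begin{equation}\label{EQ:rec}
(\mathsf Lv)_n\equiv v_{n+1}-(1+b)v_n+bv_{n-1}=h^2v_n-v_n^2.
\end{equation}

\begin{thm}[\textbf{Upper Bound}]\label{THM:upper}
Let $0<\tau<\pi$. If $h$ and $\gamma$ are small enough and \eqref{EQ:rec} has a non-constant real periodic solution, then $\gamma\leq e^{-2\pi\tau/h}$.
\end{thm}

\subsection{Bounded orbits and their limits}

\begin{lmm}\label{LMM:size}
Every bounded real solution of \eqref{EQ:rec} satisfies $0\leq v_n\leq6h^2$.
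\end{lmm}

\begin{proof}
Since $K$ is compact, the extreme values of $v_0$ over all bounded solutions are attained. At a negative minimum the two sides of \eqref{EQ:rec} cannot agree. So $v_n\geq0$, and then \eqref{EQ:rec} gives $v_n\leq1+b+h^2$.

Let $v_0=M$ be the maximum. As $h,\gamma\to0$, any limit of bounded solutions is a bounded concave sequence with second difference $-v_n^2$, hence is zero. So we may assume $M\leq1/4$.

Suppose that $M>6h^2$. Put $w_k=v_{-k}$, $s_k=w_k-w_{k+1}$ and $g(w)=w(w-h^2)$, so that
\[bs_k=s_{k-1}+g(w_k).\]
Since $s_{-1}\leq0\leq s_0$, we have $s_0\leq2M^2$ and $w_1\geq M/2>3h^2$. For $k\geq1$, as long as $w_k\geq h^2$, we have $s_k\geq s_{k-1}+g(w_k)>0$. Hence there is a first $m$ with $w_{m+1}<h^2$, and
\[s_m^2\geq\sum_{k=1}^m g(w_k)s_k\geq\int_{h^2}^{3h^2}g(w)\,dw>4h^6.\]
Since $g\geq-h^4/4$, it follows that $s_{m+j}\geq h^3$ for $0\leq j\leq4/h$. Then $w_k$ becomes negative, a contradiction.
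\end{proof}

If $\gamma=o(h)$, the substitution $v_n=h^2V(hn)$ turns \eqref{EQ:rec} in the limit into
\begin{equation}\label{EQ:ode}
V''=V-V^2.
\end{equation}

\begin{lmm}\label{LMM:strip}
For every $\tau<\pi$, the bounded real solutions of \eqref{EQ:ode} extend holomorphically to $|\Im t|\leq\tau$ with a common bound.
\end{lmm}

\begin{proof}
Apart from $V=0$, these solutions are the translates of
\[V(t)=\tfrac12-2\alpha^2(2-k^2)+6\alpha^2\operatorname{dn}^2(\alpha t,k),\qquad16\alpha^4(1-k^2+k^4)=1,\quad0\leq k\leq1.\]
For $k=0$ this is the constant $1$. For $k>0$ put $m=1-k^2$, and let $\mathsf K'\geq\frac\pi2(1+\frac m4)$ be the complementary complete elliptic integral. The distance from the poles to the real axis is
\[\mathsf K'/\alpha\geq\pi\bigl(1+\tfrac m4\bigr)(1-m+m^2)^{1/4}\geq\pi(1+m^3)^{1/4}\geq\pi.\]
The initial conditions of bounded solutions form a compact set invariant under the real flow. Continuous dependence on initial conditions along the segment $i[-\tau,\tau]$ gives the common bound.
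\end{proof}

\subsection{Energy balance}

Let $v$ be a non-constant real periodic solution of \eqref{EQ:rec}. We write $\langle\cdot\rangle$ for the mean over a period and $\|\cdot\|_2$ for the corresponding norm. The difference $d_n\equiv v_{n+1}-v_n$ satisfies
\begin{equation}\label{EQ:diff}
(\mathsf Ld)_n=(h^2-v_n-v_{n+1})d_n.
\end{equation}
The symbol of $\mathsf L$ is
\[\sigma(\xi)=(e^{i\xi}-1)(1-be^{-i\xi})=(1+b)(\cos\xi-1)+i\gamma\sin\xi.\]

Put $J=\lfloor2\pi/h\rfloor$. Choose a smooth function $\psi\geq0$ supported in $(-1,1)$ whose integer translates sum to $1$. For $j\in\Z/J\Z$, let $|j|$ be its distance to $0$, and let $P_j$ be the convolution operator whose symbol is the $2\pi$-periodic extension of $\psi(J\xi/2\pi-j)$. These operators sum to the identity, and their kernels are uniformly bounded in $\ell^1$.

For $|\xi|\leq\pi$ both factors of $\sigma$ have modulus at least $c|\xi|$, so the $l$-th derivative of $1/\sigma$ is $O(|\xi|^{-2-l})$. Therefore, in both norms $\|\cdot\|_\infty$ and $\|\cdot\|_2$,
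\begin{equation}\label{EQ:elliptic}
\|P_ju\|\leq C(h|j|)^{-2}\|P_j\mathsf Lu\|\qquad(|j|\geq3).
\end{equation}
Set
\begin{gather*}
\alpha_j=\frac{\|P_jv\|_\infty}{h^2},\qquad\beta_j=\frac{\|P_jd\|_2}{\|d\|_2},\\
A(\tau)=\sum_j\alpha_je^{\tau|j|},\qquad B(\tau)=\sum_j\beta_je^{\tau|j|}.
\end{gather*}
Lemma~\ref{LMM:size} together with \eqref{EQ:rec}, \eqref{EQ:diff} and \eqref{EQ:elliptic} gives
\begin{equation}\label{EQ:crude}
\alpha_j,\ \beta_j\leq C/(1+|j|^2).
\end{equation}

\begin{lmm}\label{LMM:balance}
For $0\leq\tau\leq\pi$ we have $\gamma\leq Ch^2e^{-\tau J}A(\tau)B(\tau)^2$.
\end{lmm}

\begin{proof}
Write $v_n=\sum_\xi\hat v(\xi)e^{i\xi n}$ with frequencies $\xi\in(-\pi,\pi]$, and let $D$ be the operator that multiplies $\hat v(\xi)$ by $i\xi$. Multiply \eqref{EQ:rec} by $Dv$ and take the real part of the mean. We obtain
\begin{equation}\label{EQ:balance}
\gamma\sum_\xi\xi\sin\xi\,|\hat v(\xi)|^2=-\Re\langle v^2Dv\rangle.
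\end{equation}
By \eqref{EQ:crude}, the part of $d$ with frequencies $|\xi|>2$ has norm at most $Ch\|d\|_2$. Hence the left side of \eqref{EQ:balance} is at least $c\gamma\|d\|_2^2$.

With $v^j=P_jv$ we have $3\langle v^2Dv\rangle=\sum_{j,k,l}S_{jkl}$, where
\[S_{jkl}=\langle(Dv^j)v^kv^l+v^j(Dv^k)v^l+v^jv^k(Dv^l)\rangle.\]
Expand $S_{jkl}$ in frequencies $\xi_1,\xi_2,\xi_3$. Only triples with sum in $2\pi\Z$ appear, each with the factor $i(\xi_1+\xi_2+\xi_3)$. Thus $S_{jkl}=0$ unless some triple has sum $\pm2\pi$.

In that case $|j|+|k|+|l|\geq J-3$. Moreover the smallest of the three frequencies, say that of $v^j$, has modulus at most $2\pi/3$, and the other two have modulus at least $\pi/2$. On the spectrum of $v^j$ the operator $D$ agrees with a fixed smooth periodic multiplier, so $v^j$ and $Dv^j$ are bounded by $Ch^2\alpha_j$. The $\|\cdot\|_2$-norms of $v^k$ and $Dv^k$ are at most $C\beta_k\|d\|_2$, and the same holds for $l$. Hence
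\[|S_{jkl}|\leq Ch^2\alpha_j\beta_k\beta_l\,e^{\tau(|j|+|k|+|l|-J)}\|d\|_2^2.\]
Summing over $j,k,l$ proves the lemma.
\end{proof}

\subsection{Decay of the spectrum}

\begin{proof}[Proof of Theorem~\ref{THM:upper}]
Consider any sequence of parameters with $h,\gamma\to0$, together with non-constant periodic solutions. By Lemma~\ref{LMM:balance} it suffices to show that $A(\tau)$ and $B(\tau)$ remain bounded.

We have $P_j(P_ku\cdot P_lu')=0$ unless $|j-k-l|\leq2$, and $|\cdot|$ is subadditive on $\Z/J\Z$. So for $N\geq3$ and $0\leq s\leq\tau$, the relations \eqref{EQ:rec}, \eqref{EQ:diff} and \eqref{EQ:elliptic} give
\begin{align}
A(s)&\leq\sum_{|j|\leq N}\alpha_je^{\tau|j|}+CN^{-2}A(s)(1+A(s)),\label{EQ:A}\\
B(s)&\leq Ce^{\pi N}+CN^{-2}B(s)(1+A(s)),\label{EQ:B}
\end{align}
where $C$ does not depend on $N$.

Lemma~\ref{LMM:balance} with $\tau=0$ shows that $\gamma=O(h^2)$. The second differences of $v$ are therefore $O(h^4)$, and since $v=O(h^2)$ its first differences are $O(h^3)$. For any choice of base points $n_0$, the piecewise linear functions with values $h^{-2}v_{n_0+n}$ at $t=hn$ are thus precompact for locally uniform convergence. Their limits $V$ are bounded solutions of \eqref{EQ:ode}.

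For fixed $j$, the numbers $h^{-2}(P_jv)_{n_0}$ converge along the same subsequences to
\[\int_{\R}\check\psi(t)e^{ijt}V(-t)\,dt,\]
where the inverse Fourier transform $\check\psi$ is entire and decays rapidly in horizontal strips. Fix $\tau<\tau'<\pi$. Shifting the contour and using Lemma~\ref{LMM:strip}, we get $\limsup\alpha_j\leq Ce^{-\tau'|j|}$.

Consequently there is a constant $C_0\geq A(0)$, independent of $N$, that bounds the sum in \eqref{EQ:A} far enough along the sequence. Choose $N$ so large that $CN^{-2}(1+2C_0)<1/2$. Then \eqref{EQ:A} excludes the value $A(s)=2C_0$. Since $A$ is continuous in $s$, we conclude that $A(\tau)<2C_0$. Now \eqref{EQ:B} bounds $B(\tau)$.
\end{proof}

\section{Positive Entropy Inside the Cusp}\label{section3}

\begin{thm}[\textbf{Lower Bound}]\label{THM:lower}
Let $\pi<\tau\leq4$. If $h$ is small enough and $0\leq\gamma\leq h^2e^{-2\pi\tau/h}$, then $\htop(f)>0$.
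\end{thm}

\subsection{Splitting and action}

Use the coordinates $X=v_n/h^2$ and $Y=(v_n-v_{n-1})/h^3$, and put $\kappa=\gamma/h$. The map becomes
\[Y'=Y+h(X-X^2-\kappa Y),\qquad X'=X+hY'.\]
This is a one-step scheme for a vector field with a saddle at the origin. For $\kappa=0$ the vector field has the homoclinic loop $V_0(t)=\frac32\cosh^{-2}(t/2)$, whose apex is $(3/2,0)$.

We use the following standard facts on such maps (see~\cite{FS}). For small $h$ and $\kappa$, the local invariant manifolds of the origin have uniform size and converge in $C^1$ to those of the vector field. They are uniformly Lipschitz in $\kappa$, and orbits on them approach the origin at the rate $Ce^{-h|n|/2}$. Indeed, the Lyapunov--Perron operator is a contraction with constants independent of $h$. By Gronwall's inequality these properties survive $O(1/h)$ further iterations.

Hence the first passages of the two invariant manifolds near the apex are analytic graphs $X=\phi^u_\kappa(Y)$ and $X=\phi^s_\kappa(Y)$ over a fixed interval around $Y=0$. Their difference $g_\kappa\equiv\phi^u_\kappa-\phi^s_\kappa$ satisfies
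\begin{equation}\label{EQ:lip}
|g_\kappa-g_0|\leq C\kappa.
\end{equation}
The homoclinic orbits given by zeros of $g_\kappa$ are called \textit{primary}.

Until the last paragraph of this section we take $b=1$. For real $v\in\ell^2(\Z)$ put
\[Q(v)=\sum_n\bigl((v_{n+1}-v_n)^2+h^2v_n^2\bigr),\qquad T(v)=\sum_nv_n^3.\]
Homoclinic orbits are the non-zero critical points of the action $\mathcal A=Q/2-T/3$. On them $Q=T$, so that $\mathcal A=Q/6=Q^3/(6T^2)$.

The form $\lambda=(v_n-v_{n-1})\,dv_n=h^5Y\,dX$ satisfies
\[f^*\lambda-\lambda=d\bigl(\tfrac12(v_{n+1}-v_n)^2+\tfrac12h^2v_n^2-\tfrac13v_n^3\bigr).\]
Sum this identity over the backward images of an unstable arc and the forward images of a stable arc. The result is the action formula of~\cite{MMP}: for primary orbits $v^1,v^2$ given by zeros $Y_1,Y_2$ of $g_0$,
\begin{equation}\label{EQ:lobe}
\mathcal A(v^1)-\mathcal A(v^2)=h^5\int_{Y_1}^{Y_2}g_0(Y)\,dY.
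\end{equation}

Let $w$ be the orbit of the point $(\phi^u_0(0),0)$, indexed so that $w_{-1}=w_0$. Equation \eqref{EQ:rec} with $b=1$ is reversible, so $w_{-1-n}=w_n$. Thus $w$ is a primary homoclinic orbit, and $Q(w)=h^5(Q_0+o(1))$ with $Q_0=\int(V_0'^2+V_0^2)\,dt$.

\begin{lmm}\label{LMM:minimizer}
The infimum of $Q^3/(6T^2)$ over $\{T>0\}$ is the action of a primary homoclinic orbit.
\end{lmm}

\begin{proof}
Take a sequence with $Q=1$ along which $T$ tends to its supremum $T_*$. Since $T(v)\leq h^{-2}\|v\|_\infty$, suitable translates have a non-zero pointwise limit $v$ along a subsequence. Put $t=Q(v)\in(0,1]$. Both $Q$ and $T$ split asymptotically into the contributions of $v$ and of the remainder. Hence
\[T_*\leq T(v)+T_*(1-t)^{3/2}\leq T_*\bigl(t^{3/2}+(1-t)^{3/2}\bigr).\]
This forces $t=1$ and $T(v)=T_*$. A positive multiple of $v$, again denoted by $v$, solves \eqref{EQ:rec} and realizes the infimum. In particular $Q(v)\leq Q(w)$.

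Since $v\geq0$, this orbit passes through the graph of $\phi^u_0$ and then follows the loop into a fixed small neighborhood of the origin. If it stays there, it lies on the local stable manifold and is primary. Otherwise it leaves again, at a time $n$ with $hn\to\infty$ as $h\to0$, and then spends at least $c/h$ steps at distance at least $c$ from the origin. In that case $Q(v)\geq h^5(Q_0+c^3-o(1))>Q(w)$, which is impossible.
\end{proof}

\subsection{A positive Fourier transform}

Put $R=\pi/h$ and
\[W(k)=h^{-1}\sum_nw_ne^{-ikh(n+1/2)}.\]
This function is real and even, and $W(k+2R)=-W(k)$. As $h\to0$ it converges locally uniformly to the Fourier transform of $V_0$, which is $6\pi k/\sinh\pi k$. Equation \eqref{EQ:rec} becomes
\begin{equation}\label{EQ:conv}
m(k)W(k)=\frac1{2\pi}\int_{-R}^RW(l)W(k-l)\,dl,\qquad m(k)=1+\frac{4\sin^2(hk/2)}{h^2}.
\end{equation}
For $|k|\leq R$ we have $c(1+k^2)\leq m(k)\leq1+k^2$.

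\begin{lmm}\label{LMM:positive}
Let $\pi<\tau\leq4$. For small $h$ we have $W(k)\geq e^{-\tau k}$ on $[R/2,3R/4]$.
\end{lmm}

\begin{proof}
Below, $N$ is a large constant, $h$ is small depending on $N$, and $|k|\leq R$.

\textit{Upper bound.} By Parseval's identity the right side of \eqref{EQ:conv} is bounded, so $|W|\leq C/m$. Put $I(s)=\int_{-R}^R|W(k)|e^{s|k|}dk$. Since $|W|$ is $2R$-periodic, \eqref{EQ:conv} and the convergence of $W$ give $I(s)\leq C+CN^{-2}I(s)^2$ for $0\leq s\leq3$, with $C$ independent of $N$. As $I(0)$ is bounded, continuity in $s$ shows that $I(3)$ is bounded. The supremum $S$ of $|W(k)|e^{3|k|}$ satisfies $S\leq C+CN^{-2}I(3)S$, so it is bounded too.

\textit{The negative part.} Let $W_\pm$ be the positive and negative parts of $W$ on $[-R,R]$, extended by zero, and put $E(k)=e^{-3(2R-|k|)}$. If $|l|\leq R<|k-l|$, then $|W(k-l)|\leq CE(k)e^{3|l|}$. Such $l$ therefore contribute $O(E(k))$ to \eqref{EQ:conv}, and
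\[mW\geq\frac1{2\pi}W_+*W_+-\frac1\pi W_+*W_--CE.\]
Let $S'=\sup W_-/E$. Then $W_+*W_-\leq I(3)S'E$. Since $W_-$ vanishes on $[-N,N]$, we get $S'\leq CN^{-2}(S'+1)$, so $S'$ is bounded. For $0\leq k\leq3R/4$ we have $E(k)\leq e^{-3R/4}e^{-\tau k}$. In this range we thus obtain
\begin{equation}\label{EQ:super}
m(k)W(k)\geq\frac1{2\pi}(W_+*W_+)(k)-e^{-\tau k}.
\end{equation}

\textit{Lower bound.} We claim that $W(k)\geq400ke^{-\tau k}$ on $[N,3R/4]$. On $[N,3N]$ this follows from the convergence of $W$, because $\tau>\pi$ and $N$ is large. Suppose that $k\geq3N$ and that the claim holds on $[k/3,2k/3]$. Then \eqref{EQ:super} gives
\[W(k)\geq\frac1{2k^2}\cdot\frac{400^2}{2\pi}\cdot\frac{2k^3}{27}\,e^{-\tau k}-e^{-\tau k}\geq400ke^{-\tau k}.\]
The claim follows by induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM:lower}]
Define a real sequence by
\[u_n=\frac{h^2}{2\pi}\int_{-R}^R|W(k)|e^{ikhn}\,dk.\]
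Then $Q(u)=Q(w)$. With $\Pi(k,l)=W(k)W(l)W(k+l)$ we have
\[T(w)=\frac{h^5}{4\pi^2}\iint_{[-R,R]^2}\Pi,\qquad T(u)=\frac{h^5}{4\pi^2}\iint_{[-R,R]^2}|\Pi|.\]
Since $W(k+l)=-W(2R-k-l)$, Lemma~\ref{LMM:positive} gives $\Pi(k,l)\leq-e^{-2\tau R}$ for $k,l\in[2R/3,2R/3+1]$. Hence $T(u)\geq(1+ce^{-2\tau R})T(w)$. By Lemma~\ref{LMM:minimizer} there is a primary orbit $v$ with
\[\mathcal A(v)\leq\mathcal A(w)-ch^5e^{-2\pi\tau/h}.\]

Two consecutive points of $w$ bound a fundamental domain of the unstable graph, and a point of $v$ divides it into two arcs. By \eqref{EQ:lobe}, the integrals of $g_0$ over these arcs have opposite signs and modulus at least $ce^{-2\pi\tau/h}$. So $g_0$ takes values of both signs of at least this size.

Finally let $0\leq\gamma\leq h^2e^{-2\pi\tau/h}$. By \eqref{EQ:lip} the analytic function $g_\kappa$ still changes sign. Thus the stable and unstable manifolds of the saddle cross topologically, and this implies positive entropy~\cite{BW}.
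\end{proof}

\section{Stable Branches over $\R$ and over $\C$}\label{section4}

In this section $a$ is arbitrary and $0<b<1$. The invariant set $K$ then has zero area. A bounded domain with boundary in $K$ has bounded orbit, so it would lie in $K$. Hence no compact subset of $K$ separates the plane. It follows that Jordan curves contained in a small neighborhood of $K$ enclose small area.

Let $\nu$ be an invariant probability measure on $K$ that gives no mass to hyperbolic sinks. At almost every point $y$, one Lyapunov exponent is non-negative and the other is at most $\log b$. By Pesin theory~\cite{BP}, the set $W^s(y)$ of points whose orbits approach that of $y$ exponentially fast is an injectively immersed line. The $n$-th image of a compact arc in it has diameter at most $b^{n-o(n)}$. The two components of $W^s(y)\setminus\{y\}$ are the \textit{branches} at $y$. The \textit{limit set} $L(\Gamma)$ of a branch $\Gamma$ is the set on which it accumulates as its parameter tends to infinity.

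\begin{thm}[\textbf{Escaping Branches}]\label{THM:branches}
Let $\mu$ be an ergodic measure on $K$ that is not supported on a hyperbolic sink. For $\mu$-almost every $x$, neither branch at $x$ is contained in $K$.
\end{thm}

\subsection{Squeezing argument}

Fix $\theta\in(b,1)$ and $\epsilon>0$ with $be^{4\epsilon}<1$.

\begin{dfn}
A point $y$ as above is \textit{$\ell$-regular} if there are $C^1$ embeddings $\Phi_n:[-1,1]^2\to\R^2$, $n\geq0$, with the following properties. Here $I_n\equiv\Phi_n(\{0\}\times[-1,1])$ and $\ell_n\equiv\ell e^{\epsilon n}$.
\begin{enumerate}
\item $\Phi_n(0)=f^n(y)$, $I_n\subset W^s(f^n(y))$, and the diameter of the image of $\Phi_n$ tends to zero.
\item $f(I_n)\subset\Phi_{n+1}(\{0\}\times[-\theta,\theta])$.
\item $\ell_n^{-1}|z-z'|\leq|\Phi_n(z)-\Phi_n(z')|\leq|z-z'|$.
\end{enumerate}
\end{dfn}

Almost every point is $\ell$-regular for some $\ell$, with charts that depend measurably on the point. To see this, take Lyapunov charts~\cite{BP}, straighten the local stable manifold by a shear, and shrink the $n$-th chart by a factor that decays at a small exponential rate.

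\begin{lmm}\label{LMM:squeeze}
For every $\ell$ there is $\delta>0$ with the following property. Let $y$ be $\ell$-regular, and let $Z\subset K$ be a continuum that meets both components of $\Phi_0([-\delta,\delta]^2)\setminus I_0$. Then
\begin{enumerate}
\item $\dist(f^n(y),f^n(Z))\to0$ as $n\to+\infty$,
\item $Z$ is not a compact arc of a stable manifold different from $W^s(y)$.
\end{enumerate}
\end{lmm}

\begin{proof}
Both claims are clear if $Z$ meets $W^s(y)$, so assume that it does not. Let $M\geq2$ be a bi-Lipschitz constant for $f$ on the $2$-neighborhood of $K$, and put $\eta=(1-\theta)/3$. Choose $\alpha>0$ so small that the numbers $r_n=\alpha b^n\ell_n^2/\eta$ satisfy
\begin{equation}\label{EQ:small}
M^2\ell_{n+1}^2r_n<\eta\qquad(n\geq0).
\end{equation}
Choose $\delta\leq r_0/3$ so that Jordan curves within $4\delta$ of $K$ enclose area at most $\alpha$.

Fix $N$. Join two points of $Z$ in the two given components by an arc $\zeta$ that lies in an arbitrarily small neighborhood of $Z$. We may assume that $f^n(\zeta)\cap I_n=\emptyset$ for $n\leq N$. We claim that for each $n\leq N$ there is a Jordan domain $D_n$ of area at most $\alpha b^n$, bounded by a subarc of $f^n(\zeta)$ and by a \textit{lid} $\sigma_n$. A lid is the $\Phi_n$-image of a segment of length at most $r_n$ that crosses the vertical axis at a single point, of height at most $1-\eta$ in modulus. We denote the image of this point by $c_n$.

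For $n=0$, take the segment in the chart that joins the ends of $\zeta$. Remove $\zeta$ from its image, and let $\sigma_0$ be the closure of the component that crosses $I_0$.

Suppose that $D_n$ is given, and measure distances in the chart $\Phi_{n+1}$. The points of $f(\sigma_n)$ in this chart are within $M\ell_{n+1}r_n$ of $f(c_n)$, while both ends of $f(I_n)$ are at distance at least $\eta/(M\ell_n)$ from $f(c_n)$. By \eqref{EQ:small}, the arc $f(\sigma_n)$ meets $I_{n+1}$ only at $f(c_n)$, and it stays at heights of modulus less than $1-2\eta$. Therefore $f(D_n)$ contains one of the two components of $I_{n+1}\setminus\{f(c_n)\}$, say the upper one.

For each $t\in[1-2\eta,1-\eta]$ consider the maximal horizontal interval through $(0,t)$ whose image lies in $f(D_n)$. Together these intervals cover an area of at most $\ell_{n+1}^2\alpha b^{n+1}$, so one of them has length at most $r_{n+1}$. Its ends lie on the boundary of $f(D_n)$ but not on $f(\sigma_n)$. We take its closure as the new lid. With the subarc of the boundary that joins its ends and avoids $f(\sigma_n)$, it bounds a domain $D_{n+1}\subset f(D_n)$. This proves the claim.

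In particular $f^N(\zeta)$ meets the image of $\Phi_N$. Also $D_N$ contains a component of $I_N\setminus\{c_N\}$, so
\[\diam f^N(\zeta)\geq\eta/\ell_N-r_N\geq\eta/(2\ell_N).\]
Since $\zeta$ is arbitrarily close to $Z$, both conclusions hold for $f^N(Z)$. The first gives (i). The second gives (ii), because $b<e^{-\epsilon}$.
\end{proof}

\subsection{Non-atomic measures}

Let $\nu$ be a non-atomic invariant measure, not necessarily ergodic. Every stable manifold is $\nu$-null, by Poincar\'e recurrence for $\nu\times\nu$.

Every set of positive measure contains a compact set of positive measure on which $\ell$ is constant and $\Phi_0$ varies continuously in $C^1$. Restrict further to a small neighborhood of a point in the support of the restricted measure. We obtain a set $P$ of positive measure, which we call a \textit{block}, and a coordinate rectangle containing $P$. The arcs $I_0(y)$, $y\in P$, cross this rectangle as vertical graphs that depend continuously on $y$. Lemma~\ref{LMM:squeeze} applies to any continuum in $K$ that meets the rectangle on both sides of such a graph.

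Let $\pi(y)$ be the position at which the graph of $y$ crosses a fixed horizontal line. The measure $\pi_*(\nu|_P)$ has no atoms.

\begin{lmm}\label{LMM:null}
Let $\mathcal L$ be the union of the limit sets of all branches contained in $K$. If $\nu$ is a non-atomic invariant measure, then every Borel subset of $\mathcal L$ is $\nu$-null.
\end{lmm}

\begin{proof}
Otherwise $\mathcal L$ contains a block $P$. For a non-atomic measure on the line, almost every point has one-sided neighborhoods of positive measure on both sides. Apply this to $\pi_*(\nu|_{P\cap B})$ for $B$ in a countable basis. We find $y\in P$ such that each neighborhood of $y$ contains positive measure sets of points $y'\in P$ with $\pi(y')>\pi(y)$ and with $\pi(y')<\pi(y)$.

Let $\Gamma\subset K$ be a branch with $y\in L(\Gamma)$. The compact arc $I_0(y)$ contains at most a bounded parameter interval of $\Gamma$. Hence the rectangle contains a point $z\in\Gamma$ off the graph of $y$. Choose $y'\in P$ whose graph separates $z$ from $y$ and whose stable manifold does not contain $\Gamma$. Since $\Gamma$ accumulates on $y$, a compact arc of $\Gamma$ has its ends on opposite sides of this graph. This contradicts (ii) of Lemma~\ref{LMM:squeeze}.
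\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM:branches} for non-atomic $\mu$]
Suppose that the claim fails. By ergodicity almost every $x$ has a branch in $K$. Let $Z(x)$ be the union of the closures of these branches and $L(x)$ the union of their limit sets. Both sets are compact and depend measurably and equivariantly on $x$, and $Z(x)$ is a continuum containing $x$.

Consider the compact space of pairs $(L,z)$, where $L\subset K$ is compact and $z\in L$. By the Krylov--Bogolyubov argument it carries an invariant measure whose first marginal is the distribution of $L(x)$. Its second marginal $\nu$ is invariant. By Lusin's theorem, $\nu$ is carried by a $\sigma$-compact subset of $\mathcal L$. Lemma~\ref{LMM:null} shows that $\nu$ has an atom $q$. Hence $\{x:q\in L(x)\}$ has positive $\mu$-measure and contains a block $P$.

The triples $(x,y,x')\in P^3$ on three different stable manifolds with $\pi(x)<\pi(y)<\pi(x')$ form a set of positive measure. For each of them $Z(x)\cup Z(x')$ is a continuum, since both sets contain $q$. By (i) of Lemma~\ref{LMM:squeeze}, the function $\dist(y,Z(x)\cup Z(x'))$ tends to zero along the orbit of the triple. By Poincar\'e recurrence it vanishes for almost all of these triples.

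On the other hand $Z(x)\subset W^s(x)\cup L(x)$ is $\mu$-null by Lemma~\ref{LMM:null}. This contradicts Fubini's theorem.
\end{proof}

\subsection{Periodic points over $\R$}

Let $p$ be a periodic point that is not a hyperbolic sink, and suppose that a branch $\Gamma$ at $p$ lies in $K$. Let $F$ be an iterate of $f$ that fixes $p$ and preserves $\Gamma$. The set $L=L(\Gamma)$ is an $F$-invariant continuum that does not separate the plane.

Let $q\in L$ be a fixed point of $F$. It is not a hyperbolic sink, because nearby points of $\Gamma$ converge to $p$. Its eigenvalues therefore have the same sign and satisfy $|\lambda_s|<1\leq|\lambda_c|$. Choose a small closed box $B_q$ with $C^1$ coordinates in which the local stable manifold is the vertical axis and a locally invariant curve for $\lambda_c$ is the horizontal axis. We take these boxes disjoint and free of other fixed points.

\begin{lmm}\label{LMM:index}
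The eigenvalues at $q$ are positive, and the fixed point index of $q$ is at most $0$.
\end{lmm}

\begin{proof}
If the eigenvalues are negative, then $q\neq p$. For $z\in\Gamma$ close to $q$, the points $z$ and $F(z)$ then lie on opposite sides of the vertical axis. This contradicts (ii) of Lemma~\ref{LMM:squeeze}.

Since $q$ is an isolated fixed point, each half of the horizontal axis is either attracted or repelled. On the side of an attracted half, nearby points converge to $q$ more slowly than exponentially, so they do not belong to $\Gamma$. But $\Gamma$ has points off the vertical axis arbitrarily close to $q$. Hence at least one half is repelled, and the index is $0$ or $-1$.
\end{proof}

We will use a lemma of Franks~\cite[Proposition 1.3]{Fr}. Let $G$ be an orientation-preserving homeomorphism of the plane with isolated fixed points. Suppose that $U_1,\dots,U_n,U_{n+1}=U_1$ are open disks, pairwise equal or disjoint, such that $G(U_i)\cap U_i=\emptyset$ and some positive iterate of $U_i$ meets $U_{i+1}$. Then $G$ has a fixed point of positive index. Such a family is called a \textit{periodic disk chain}.

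\begin{prp}\label{PRP:connection}
For some fixed point $q\in L$, the branch $\Gamma$ contains an arc of the horizontal axis of $B_q$ whose backward orbit stays in $B_q$ and tends to $q$.
\end{prp}

\begin{proof}
We first show that some $z'\in\Gamma$ has its whole backward orbit in one box. Suppose that there is no such point.

Choose open disks $L\subset U\subset U'$ such that $F(U)\subset U'$ and all fixed points in $U'$ belong to $L$. We may assume that the boxes lie in $U$. Write $z\to z'$ if there are orbit segments of positive length in $U$ that start arbitrarily close to $z$ and end arbitrarily close to $z'$. Let $E$ be the set of points $z\in L\cap B_q$ with $F(z)\notin\operatorname{int}B_q$, for some $q$. It is compact and contains no fixed point.

Let $z\in L$. If its $\omega$-limit set contains a point $z'$ that is not fixed, then $z'\to z'$. Otherwise $F^n(z)$ converges to a fixed point $q\in L$, and it lies in $\operatorname{int}B_q$ for all $n\geq n_0$, say. Take points $z_k\in\Gamma$ that tend to $z$ and whose parameters tend to infinity. For large $k$ the orbit of $z_k$ leaves $B_q$ after time $n_0$. Indeed, otherwise $q=p$ and $F^{n_0}(z_k)$ lies on the vertical axis, which bounds its parameter.

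The exit times tend to infinity. So the last points before the exit accumulate on a point $z'\in\overline\Gamma\setminus\{p\}$ whose backward orbit stays in $B_q$. By assumption $z'\notin\Gamma$. Therefore $z'\in E$ and $z\to z'$.

We thus obtain either a non-fixed point of $L$ related to itself, or an infinite sequence $e_1\to e_2\to\cdots$ in $E$. Both give a periodic disk chain whose connecting orbits lie in $U$. In the second case, take a small disk around an accumulation point of the sequence, with no $e_i$ on its boundary. Then add much smaller disks around the terms that occur between two consecutive visits to it.

Following Brown~\cite{Br}, remove from the plane the fixed points outside $L$ and pass to the universal cover. Lift $U'$, and let $G$ be the lift of $F$ that preserves the resulting copy of $L$. The chain lifts to a periodic disk chain for $G$. By Lemma~\ref{LMM:index} no fixed point of $G$ has positive index. This contradicts the lemma of Franks.

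So there is $z'\in\Gamma$ whose backward orbit stays in some $B_q$. It lies on a repelled half of the horizontal axis. The points $z'$ and $F^{-1}(z')$ are joined by an arc of this axis and by an arc of $\Gamma$, and both arcs have bounded backward orbit. If they were different, they would enclose a domain with bounded backward orbit. This is impossible, since $F^{-1}$ expands area.
\end{proof}

\subsection{Periodic points over $\C$}

It remains to exclude the arc in Proposition~\ref{PRP:connection}. For two hyperbolic saddles this is a theorem of Ushiki~\cite{Us}, and we adapt his idea.

Let $\Psi:\C\to\C^2$ be the injective holomorphic immersion that parametrizes the complex stable manifold of $p$ associated with its contracting eigenvalue. Its image contains $\Gamma$.

\begin{lmm}\label{LMM:maximal}
A connected immersed complex curve that shares an arc with $\Gamma$ is contained in $\Psi(\C)$.
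\end{lmm}

\begin{proof}
The germs of smooth complex curves in $\C^2$ form a Hausdorff complex manifold of dimension one. Let $S$ be the component that contains the germs of $\Psi$. By the identity principle it also contains the germs of the given curve. The Riemann surface $S$ has non-constant holomorphic functions, so it is not compact. It receives an injective holomorphic map from $\C$. By uniformization $S\cong\C$, and this map is onto.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM:branches} for periodic $\mu$]
Let $q$ be given by Proposition~\ref{PRP:connection}. If $\lambda_c>1$, the complex unstable manifold of $q$ lies in $\Psi(\C)$ by Lemma~\ref{LMM:maximal}. Its points then have bounded orbits, so it is a bounded entire curve. This is absurd.

Suppose that $\lambda_c=1$, and put $\lambda=1/\lambda_s$. We use the repelling petal of $q$ (cf.~\cite{Ue}), whose construction we recall. The fixed point $q$ is isolated in $\C^2$. After straightening a high jet of its formal center manifold, we have real analytic coordinates and an integer $k\geq1$ such that
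\[F^{-1}(x,y)=(x+\beta x^{k+1},\ \lambda y)+O\bigl(|x|^{k+2}+|xy|+|y|^2\bigr),\qquad|\beta|=1/k.\]
Near the origin, $F^{-1}$ preserves the inequality $|y|>|x|^{k+1}$ and expands $|y|$ where it holds. So the backward images of our arc eventually satisfy $|y|\leq|x|^{k+1}$. They tend to the origin, and after changing the sign of $x$ if necessary we have $x>0$ on them and $\beta=-1/k$.

Put $s=x^{-k}$ and $t=y/x^{k+1}$. For large $\Re s$ and $|t|\leq2$ the map reads
\[(s,t)\longmapsto(s+1,\ \lambda t)+O(|s|^{-1/k}).\]
By the Cauchy estimates its derivative is close to $\operatorname{diag}(1,\lambda)$ on $|t|\leq1$. The graph transform shows that, over a half-plane $H=\{\Re s>s_*\}$, the points whose orbits stay in $|t|\leq1$ form a holomorphic graph $\iota:H\to\C^2$. We have $F^{-1}\circ\iota=\iota\circ g$ with $g(s)=s+1+O(|s|^{-1/k})$.

The curve $\iota(H)$ shares an arc with $\Gamma$. By Lemma~\ref{LMM:maximal} its points have bounded orbits, so the maps $F^n\circ\iota$ are uniformly bounded on $H$. Let $s_0\in H$ and $s_n=g^n(s_0)$, so that $\Re s_n\geq\Re s_0+n/2$. The Cauchy estimates give
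\[(F^n\circ\iota)'(s_n)=O(1/n),\qquad g'(s_n)=1+O(n^{-1-1/k}).\]
In particular $(g^n)'(s_0)$ is bounded. Differentiating $\iota=F^n\circ\iota\circ g^n$ and letting $n\to\infty$, we get $\iota'(s_0)=0$. This is a contradiction.
\end{proof}

\section{Synthesis: Proof of the Main Theorem}\label{section5}

In the next two subsections $(a,b)$ is close to $(-1,1)$, with $b<1$ and $\Delta>0$. By Lemma~\ref{LMM:size}, the set $K$ is then close to the point $(1,1)$.

\subsection{Odometers on the boundary}

A smooth area-contracting embedding of a closed disk $\mathbb D$ into its interior is \textit{mildly dissipative} if, for every ergodic measure not supported on a hyperbolic sink and almost every $x$, the component of $W^s(x)\cap\mathbb D$ through $x$ separates $\mathbb D$. We use the following results from the introduction of~\cite{CPT}.

\begin{thm}[\textbf{Crovisier--Pujals--Tresser}]\label{THM:CPT}
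Let $g$ be mildly dissipative with zero entropy.
\begin{enumerate}
\item Each chain recurrence class of $g$ is either an odometer or the orbit of a continuum of fixed points of some iterate of $g$.
\item If $g$ is a $C^1$-limit of smooth maps with positive entropy, then it is infinitely renormalizable. In particular it has an odometer.
\end{enumerate}
\end{thm}

To apply this theorem we truncate $f$. Choose a smooth function $\chi:\R\to(-6,6)$ with $0<\chi'\leq1$, such that $\chi(s)=s$ for $|s|\leq5$ and $\chi'(s)\leq1/100$ for $s\geq8$. Put
\[\tilde f(x,y)=\bigl(\chi(x^2-a-by),\ x\bigr),\qquad\mathbb D=\{(x/7)^2+(y/15)^2\leq1\}.\]
This map embeds $\mathbb D$ into its interior, contracts area, and agrees with $f$ near $K$. It sends $\mathbb D\cap\{|x|\geq5\}$ into the convex set $\mathbb D\cap\{x\geq5\}$, on which it contracts the norm $\max(|x|,|y|/2)$. So every point of $\bigcap_n\tilde f^n(\mathbb D)$ either belongs to $K$ or converges to one additional sink. In particular $\tilde f$ and $f$ have the same entropy.

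\begin{lmm}\label{LMM:mild}
The map $\tilde f$ is mildly dissipative.
\end{lmm}

\begin{proof}
Extend $\tilde f|_{\mathbb D}$ to a diffeomorphism of the plane. The number of branches at $x$ that are contained in $\mathbb D$ does not decrease along orbits, so it is constant almost everywhere. Hence, almost surely, all backward images of such a branch are contained in $\mathbb D$ as well. Its points do not converge to the additional sink, so it is a branch of $f$ contained in $K$. By Theorem~\ref{THM:branches} there are no such branches. Thus both branches at almost every point reach $\partial\mathbb D$.
\end{proof}

\begin{prp}\label{PRP:odometers}
If $(a,b)\in\partial\cZ$, then $f_{a,b}$ has an odometer. If moreover $(a_j,b_j)\to(a,b)$ and $\cC_j$ is an odometer of $f_{a_j,b_j}$, then every limit of the invariant measures of the $\cC_j$ is the invariant measure of an odometer of $f_{a,b}$.
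\end{prp}

\begin{proof}
The first claim follows from Lemma~\ref{LMM:mild} and (ii) of Theorem~\ref{THM:CPT}.

For the second, the supports of the measures are minimal sets. Any Hausdorff limit of them is chain transitive, so it lies in one chain recurrence class of $\tilde f$. Suppose that this class is not an odometer. Since each iterate has finitely many fixed points, the class is a single periodic orbit. Near this orbit, the return maps of nearby maps are either contractions or reduce, on a locally invariant center-unstable curve, to diffeomorphisms of an interval. In both cases all minimal sets close to the orbit are periodic. This is a contradiction.
\end{proof}

\subsection{Rotation numbers}\label{subsection5.2}

Let $e=(x^-,x^-)$ be the attracting fixed point. For $z=(x,y)$ and $v=x^+-x$ we have
\[f(z)-e=M_z(z-e),\qquad M_z=\begin{pmatrix}1+b-v&-b\\1&0\end{pmatrix}.\]
Near $K$ the matrix $M_z$ is close to the unipotent matrix $M_*$ given by $b=1$ and $v=0$. In particular it has no negative eigenvalue. So the angle $\Theta(z)\in(-\pi,\pi)$ from $z-e$ to $f(z)-e$ is continuous in $z\neq e$ and in the parameters.

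\begin{dfn}
The \textit{rotation number} of an odometer $\cC$ with invariant measure $\mu$ is $\rho(\cC)\equiv\frac1{2\pi}\int\Theta\,d\mu$.
\end{dfn}

\begin{prp}\label{PRP:rotation}
The rotation number of an odometer is rational and positive. It tends to zero, uniformly over all odometers, as $(a,b)\to(-1,1)$.
\end{prp}

\begin{proof}
The set $\cC\subset K$ misses $e$ and does not separate the plane. So $\arg(z-e)$ has a continuous branch $\vartheta$ near $\cC$. On a small forward invariant neighborhood $U$ of $\cC$, the function $(\Theta+\vartheta-\vartheta\circ f)/2\pi$ is continuous and takes integer values. Finitely many components of $U$ meet $\cC$, and $f$ maps each of them into another. The values of this function along an orbit in $\cC$ are therefore eventually periodic. Hence $\rho(\cC)$ is rational.

The action of $M_z$ on angles lifts to an increasing map of $\R$ that commutes with translation by $\pi$ and sends $\pi/2$ to $\pi$. Along an orbit, the lifted angle of $f^n(z)-e$ thus never crosses a level of $\pi/2+\pi\Z$ downward. It crosses such a level whenever $x_n-x^-=h^2-v_n$ changes sign.

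Integrating \eqref{EQ:rec} gives $\int v(h^2-v)\,d\mu=0$. The integrand does not vanish almost everywhere, since bounded solutions of $\mathsf Lv=0$ are constant. As $v\geq0$, the factor $h^2-v$ takes both signs on sets of positive measure. By ergodicity, sign changes occur with positive frequency. Hence $\rho(\cC)>0$.

Finally, the lift of $M_*$ has a fixed point, so each of its iterates moves angles by less than $\pi$. Given $n$, for parameters close enough to $(-1,1)$ every sum of $n$ consecutive values of $\Theta$ along an orbit in $K\setminus\{e\}$ is at most $2\pi$. Then $\rho(\cC)\leq1/n$.
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of the Main Theorem]
For $b\leq1$, claim (i) follows from Theorem~\ref{THM:upper} and Katok's theorem, and claim (ii) follows from Theorem~\ref{THM:lower}. In both cases we take $\tau$ close to $\pi$. Passing to the inverse map replaces $h$ by $h/\sqrt b$ and $|1-b|$ by $|1-b|/b$. Since $\varepsilon$ is arbitrary, the two claims hold for $b>1$ as well.

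To prove (iii), use $(h,\gamma)$ as coordinates on the parameter region $\{\Delta>0\}$. Suppose that for some $\gamma_0,h_0>0$, at each parameter of
\[\mathcal B\equiv\partial\cZ\cap\bigl((0,h_0]\times[0,\gamma_0]\bigr)\]
all odometers have the same rotation number. We may decrease $\gamma_0$ and then $h_0$. By (ii), the side $\gamma=0$ of this rectangle misses $\cZ$. By (i), the side $\gamma=\gamma_0$ lies in the interior of $\cZ$.

By Proposition~\ref{PRP:odometers}, the rotation number is then a well-defined continuous function $\rho$ on $\mathcal B$. By Proposition~\ref{PRP:rotation} it is constant on connected subsets, and it has a lower bound $\rho_0>0$ on the compact set $\mathcal B\cap\{h=h_0\}$.

Let $0<h_1<h_0$. The closed set $\partial\cZ$ separates the top of the rectangle $[h_1,h_0]\times[0,\gamma_0]$ from its bottom. Therefore it contains a continuum in this rectangle that joins the two vertical sides. This yields a point of $\mathcal B$ with $h=h_1$ and $\rho\geq\rho_0$. By (i), these points tend to $(-1,1)$ as $h_1\to0$. This contradicts Proposition~\ref{PRP:rotation}.

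Hence every neighborhood of $(-1,1)$ contains a parameter of $\partial\cZ\cap\{b<1\}$ with two odometers of different rotation numbers. This proves (iii).
\end{proof}

\begin{proof}[Proof of the Main Corollary]
By (iii), the point $(-1,1)$ is a non-isolated point of $\partial\cZ$. By (i), all other nearby parameters with $\Delta\leq0$ are interior points of $\cZ$. So the nearby boundary points have $\Delta>0$, and (i) and (ii) give the stated limit.

Suppose that a non-constant real analytic path in $\partial\cZ$ starts at $(-1,1)$. For small $t>0$, both $1-b(t)$ and $\Delta(t)$ are non-zero along it. Hence both vanish to finite order at $t=0$. It follows that $h\log|1-b|\to0$ along the path, a contradiction. The last assertion of the corollary follows from the curve selection lemma.
\end{proof}

\end{document}
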